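\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{teo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
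\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PBr}{PBr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\depth}{depth}
\newcommand{\Sn}{\Stab^{\circ}_{\mathrm{n}}}
\newcommand{\RHom}{R\mathcal{H}om}

\title[Stability conditions on threefold flops]{Connectedness of the stability manifold of a threefold flopping contraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toda and Hirano--Wemyss described one connected component of the space of Bridgeland stability conditions of a threefold flopping contraction. We prove that there is no other component, for any number of flopping curves and for any threefold with Gorenstein terminal singularities. We also classify the hearts of finite length and the simple complexes, in particular the spherical objects. These results were known when the exceptional curve is irreducible.
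\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability conditions and threefold flops}
Let $R$ be a complete local $\CC$-algebra of dimension three with a Gorenstein terminal singularity. Let $f:Y\to\Spec R$ be a \emph{flopping contraction}, that is, a projective birational morphism from a threefold with Gorenstein terminal singularities whose exceptional locus $C$ is a curve. The curve $C$ is connected, and its irreducible components $C_1,\dots,C_n$ are smooth and rational. We write
\[
\cD(Y)=D^b_C(\coh Y)
\]
for the bounded derived category of complexes supported on $C$, and $\Stab\cD(Y)$ for its manifold of stability conditions \cite{Bri07}.

Bridgeland \cite{Bri02} and Chen \cite{Che02} proved that a flop $Y'$ of $Y$ gives rise to an equivalence $\cD(Y')\to\cD(Y)$, called a \emph{flop functor}. Building on work of Van den Bergh \cite{VdB04}, Wemyss \cite{Wem18} placed these functors in the larger family of \emph{mutation functors}. For smooth $Y$, Toda \cite{Tod08} studied a distinguished component $\Sn(Y)$ of the space of normalized stability conditions. Hirano--Wemyss \cite{HW23} then showed, for every flopping contraction, that $\Sn(Y)$ is a regular covering of the complement of a complexified affine hyperplane arrangement. Its deck transformations are compositions of mutation functors. Over each alcove of the real arrangement there lie certain hearts of finite length, which we call \emph{alcove hearts}. We call an equivalence \emph{standard} if it is composed of flop functors and deck transformations (cf.\ section~\ref{sec_component}).

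This description concerns a single component. Whether $\Stab\cD(Y)$ has further components depends on whether $\cD(Y)$ has t-structures and autoequivalences which mutation does not produce. The following cases were known.
\begin{itemize}
\item For the minimal resolution of a surface singularity of type $A$, Ishii--Uehara \cite{IU05} classified the spherical objects, and Ishii--Ueda--Uehara \cite{IUU10} proved that the stability manifold is connected.
\item Keating--Smith \cite{KS24} classified the spherical objects for the Atiyah flop.
\item Hara--Wemyss \cite{HaW} treated the subcategory of complexes $E$ with $Rf_*E=0$. It is governed by a finite arrangement.
\item For any $n$, Shimpi \cite{Shi25a} classified the hearts in $\cD(Y)$ which are a single tilt away from the category of perverse sheaves. For $n=1$, he classified the complexes without negative self-extensions and deduced that $\Stab\cD(Y)$ is connected \cite{Shi25b}.
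\end{itemize}
Connectedness is not a formal matter. Nordskova \cite{Nor26} and Ouchi--Yoshida \cite{OY26} have shown that it fails for quintic threefolds, where twists in rigid rational curves produce new components. In this article, we settle the question for all flopping contractions.

\subsection{Connectedness of the stability manifold}
Our main result is the following.

\begin{teo}[Theorems \ref{teo_hearts} and \ref{teo_connected}]
\label{intro_connected}
Let $Y\to\Spec R$ be a flopping contraction. Every stability condition on $\cD(Y)$ has the support property, and the manifold $\Stab\cD(Y)$ is connected. Moreover, every bounded heart of finite length in $\cD(Y)$ is a shift of an alcove heart.
\end{teo}

A common approach to such statements is to shorten, by successive mutations, the interval of degrees in which a given heart lives. For a finite arrangement, this process stops. For an affine arrangement, the sequence of alcoves may escape to infinity. We measure instead the interval separately at each closed point $y\in C$. If $\cE$ is a class of objects without negative extensions, its \emph{local amplitude} at $y$ is
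\[
m(y)=\sup_{E\in\cE}\,\sup\{i\ |\ \cH^i(E)_y\neq0\}-\inf_{E\in\cE}\depth_yE .
\]
When $\cE$ is a bounded heart, $m(y)$ is the cohomological amplitude of the skyscraper sheaf $\cO_y$ with respect to $\cE$.

\begin{teo}[Theorem \ref{teo_reduction} and Corollary \ref{cor_skyscrapers}]
\label{intro_reduction}
Let $\cE\subset\cD(Y)$ be a uniformly bounded class of objects without negative extensions. There is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that $\Psi^{-1}\cE$ has local amplitude at most $0$ at every point. In particular, for any bounded heart $\cA$, we can choose $\Psi$ so that each object $\Psi(\cO_{y'})$ lies in a shift of $\cA$.
\end{teo}

The proof of Theorem \ref{intro_reduction} is a double induction. If the maximum $m$ of the local amplitude is positive, we show that it is attained on a union of curves. We contract these curves and find, over each resulting point, an alcove heart on which the amplitude is still at most $m$. This heart carries a torsion pair whose two halves have amplitude less than $m$. The torsion pair determines a new model $Y'$, on which the value $m$ is attained on fewer curves. An infinite sequence of mutations does no harm here, since we only use the direction in which it escapes.

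We do not address the question of whether the stability manifold is simply connected.

\subsection{Simple complexes and autoequivalences}
An object $E$ of $\cD(Y)$ is a \emph{simple complex} if $\End(E)=\CC$ and $\Hom(E,E[i])=0$ for $i<0$. Spherical objects are examples, and so are the images of skyscraper sheaves under equivalences. In section~\ref{sec_simple}, we carry the induction one step further for these objects.

\begin{teo}[Theorem \ref{teo_simple} and Corollary \ref{cor_auto}]
Up to a shift, every simple complex in $\cD(Y)$ is a simple object of an alcove heart or the image of a skyscraper sheaf under a standard equivalence. Up to a shift, every autoequivalence of $\cD(Y)$ preserves $\Sn(Y)$ and is the composition of a standard equivalence with an equivalence which takes sheaves to sheaves.
\end{teo}

\section{The distinguished component and its hearts}
\label{sec_component}
In this section, we fix the notation and state the results of \cite{Tod08,Wem18,HW23} on which we rely. Our conventions on tilts, stability conditions and depth are collected in Appendix~\ref{appendix}.

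\subsection{The covering map}
Let $\cS=\cS(Y)$ be the category of coherent sheaves supported on $C$. It is a noetherian bounded heart in $\cD=\cD(Y)$. A sheaf is \emph{pure} if it has no nonzero subsheaf with finite support. Set
\[
N_1=\bigoplus_{i=1}^n\ZZ[C_i],\qquad N^1=\Hom(N_1,\RR)=\Pic(Y)\otimes\RR .
\]
An element of $N^1$ is \emph{ample} (resp.\ \emph{nef}) if it is positive (resp.\ non-negative) on each $[C_i]$. The support cycle $\beta$ and the Euler characteristic $\chi$ identify the Grothendieck group $K(\cD)$ with $N_1\oplus\ZZ$. All the skyscraper sheaves have the same class $\delta=(0,1)$.

For $B,\omega\in N^1$, we set
\[
\theta_B=\chi-B\cdot\beta,\qquad Z_{B,\omega}=-\theta_B+\sqrt{-1}\;\omega\cdot\beta .
\]
A stability condition is \emph{normalized} if its central charge takes $\delta$ to $-1$, that is, if it is of the form $Z_{B,\omega}$. We then say that it \emph{lies over} $(B,\omega)$. For $\omega$ ample, there is a stability condition $\sigma_{B,\omega}$ over $(B,\omega)$ with $\cP(0,1]=\cS$, and the skyscraper sheaves belong to its slice $\cP(1)$. We write $\Sn(Y)$ for the connected component of the space of normalized stability conditions which contains the $\sigma_{B,\omega}$.

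The contraction $f$ determines a finite set $\Delta\subset N_1\setminus\{0\}$ of \emph{restricted roots}, which contains the classes $[C_i]$. The \emph{walls} are the hyperplanes $\{B\ |\ B\cdot\alpha=k\}$, for $\alpha\in\Delta$ and $k\in\ZZ$. A point of $N^1$ is \emph{generic} if it lies on no wall, and the \emph{alcoves} are the connected components of the set of generic points. The alcoves are bounded, and a bounded set meets only finitely many of them. The \emph{chambers} are the connected components of the complement of the linear hyperplanes $\alpha^\perp$, $\alpha\in\Delta$.

\begin{teo}[{\cite{Tod08,Wem18,HW23}}]
\label{teo_HW}\mbox{}
\begin{itemize}
\item[$\mathrm{(i)}$] The central charge makes $\Sn(Y)$ a regular covering of the set of pairs $(B,\omega)$ such that no $\alpha\in\Delta$ satisfies both $\omega\cdot\alpha=0$ and $B\cdot\alpha\in\ZZ$. The deck transformations are induced by a group $\PBr(Y)$ of autoequivalences of $\cD(Y)$, which are composed of mutation functors and act trivially on $K(\cD)$.
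\item[$\mathrm{(ii)}$] Suppose that $\sigma\in\Sn(Y)$ lies over $(B,\omega)$, with $B$ in an alcove $A$. Then $\cP(\frac12,\frac32]$ is of finite length, and its simple objects $S_0,\dots,S_n$ satisfy
\[
A=\{B'\in N^1\ |\ \theta_{B'}(S_j)>0\text{ for all }j\}.
\]
\item[$\mathrm{(iii)}$] For each chamber $\mathfrak{c}$, there is an iterated flop $Y'$ of $Y$ and a composition of flop functors $\cD(Y')\to\cD(Y)$ which preserves $\delta$, maps $\Sn(Y')$ onto $\Sn(Y)$ and identifies the ample cone of $Y'$ with $\mathfrak{c}$.
\end{itemize}
\end{teo}

Our normalization differs from that of \cite{HW23} by a rotation. In (iii), the two spaces $N^1$ are identified through the induced isomorphism of the groups $N_1=K(\cD)/\ZZ\delta$.

\begin{de}
A \emph{standard equivalence} is a composition of equivalences as in (iii) and of elements of the groups $\PBr$. An \emph{alcove heart} is a category $\cP(\frac12,\frac32]$ as in (ii), and $A$ is called its alcove.
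\end{de}

By (i), a point $B$ is generic if and only if $(B,0)$ is in the image of $\Sn(Y)$. Therefore, standard equivalences take alcove hearts to alcove hearts.

\begin{cor}
\label{cor_models}
Suppose that $\sigma\in\Sn(Y)$ lies over $(B,\omega)$, with $\omega$ in a chamber $\mathfrak{c}$. Then $\sigma=\Psi(\sigma_{B',\omega'})$ for a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ which identifies the ample cone of $Y'$ with $\mathfrak{c}$.
\end{cor}

\begin{proof}
Let $\Psi_0$ be given by (iii). We have $Z_{B,\omega}\circ\Psi_0=Z_{B',\omega'}$ with $\omega'$ ample. The stability conditions $\Psi_0(\sigma_{B',\omega'})$ and $\sigma$ lie over the same point, so they differ by a deck transformation.
\end{proof}

\begin{rem}
\label{rem_tube}
Let $\cB$ be an alcove heart with alcove $A$. For each $(B,\omega)\in A\times N^1$, there is a stability condition over $(B,\omega)$ with $\cP(\frac12,\frac32]=\cB$. These form a connected family, so all of them belong to $\Sn(Y)$. Since the fibres of the covering are countable, there are only countably many alcove hearts.
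\end{rem}

\subsection{Numerical torsion pairs}

\begin{lem}
\label{lem_numerical}
Let $\cA$ be either $\cS$ or an alcove heart, and let $B$ be generic. There is a unique torsion pair $(\cT_B,\cF_B)$ in $\cA$ such that $\theta_B$ is positive on the nonzero objects of $\cT_B$ and negative on those of $\cF_B$. The corresponding tilt $\cA_B$ is an alcove heart whose alcove contains $B$. The torsion pair depends only on this alcove.
\end{lem}

\begin{proof}
The class $\cT_B$ must consist of the objects all of whose nonzero quotients have $\theta_B>0$. This proves uniqueness. By Theorem \ref{teo_HW} (ii), the other claims follow once we find a point of $\Sn(Y)$ over some $(B,\omega)$ for which $\cP(\frac12,\frac32]$ is a tilt of $\cA$.

If $\cA=\cS$, we take $\sigma_{B,\omega}$ with $\omega$ ample. Otherwise, let $B_0$ be in the alcove of $\cA$, let $\omega=B-B_0$, and consider the stability condition $(Z,\cP)$ over $(B_0,\omega)$ given by Remark \ref{rem_tube}. The shears $Z+s\,\mathrm{Im}Z$, for $0\leq s\leq1$, define a path in $\Sn(Y)$ along which the semistable objects do not change. Its endpoint lies over $(B,\omega)$. The objects with phases in $(\frac12,\frac32]$ at the endpoint form the category $\cP(\frac34,\frac74]$, which is a tilt of $\cA$.
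\end{proof}

\begin{rem}
\label{rem_local}
Let $V\subset C$ be a connected union of curves. There is a partial contraction of $Y$ which contracts exactly $V$. By completing its target at the image of $V$, we obtain a flopping contraction $Y_V$ with exceptional curve $V$. The categories $\cS(Y_V)\subset\cD(Y_V)$ identify with the subcategories $\cS_V\subset\cD_V$ of objects of $\cS\subset\cD$ supported on $V$. Thus the results of this section and of the next one also apply to $\cD_V$.
\end{rem}

\section{Torsion classes and alcoves}
In this section, we compare arbitrary torsion classes with the numerical ones. The first lemma is a version of the mutation of torsion classes of Demonet--Iyama--Jasso \cite{DIJ19}. For the category of perverse sheaves, Shimpi \cite{Shi25a} gives a complete classification of the torsion classes. We need less precise statements, but for all alcove hearts, and we prove them directly.

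\begin{lem}
\label{lem_step}
Let $\cA$ be either $\cS$ or an alcove heart. Let $\cT$ be a torsion class in $\cA$ such that $\cT\subsetneq\cT_B$ for a generic $B$. Then there is a generic $B'$ with $\cT\subset\cT_{B'}\subsetneq\cT_B$.
\end{lem}

\begin{proof}
Take an object of $\cT_B$ which is not in $\cT$, and let $U\neq0$ be its quotient by its $\cT$-torsion part. Let $S$ be a simple subobject of $U$ in $\cA_B$. Then $S$ lies in $\cT_B$, and the kernel of $S\to U$ in $\cA$ lies in $\cF_B$. It follows that $\Hom(\cT,S)=0$.

By Theorem \ref{teo_HW} (ii), the alcove of $B$ is a simplex with a facet on which the value at $S$ vanishes. Let $B_0$ be a general point of this facet, and let $B'$ be in the alcove on its other side. By continuity, $\theta_{B_0}$ is non-negative on $\cT_{B'}$ and non-positive on $\cF_{B'}$. Moreover, an object of $\cA_B$ with $\theta_{B_0}\leq0$ is an iterated extension of copies of $S$.

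An object of $\cT\cap\cF_{B'}$ is such an extension and has no nonzero map to $S$, so it is zero. Hence $\cT\subset\cT_{B'}$. If $F\in\cT_{B'}\cap\cF_B$, then $F[1]$ is such an extension, so it lies in $\cA$, and $F=0$. Hence $\cT_{B'}\subset\cT_B$. The inclusion is strict because $\theta_{B'}(S)<0$.
\end{proof}

\begin{prop}
\label{prop_sheaves}
Let $(\cT,\cF)$ be a torsion pair in $\cS$ such that $\cO_{C_i}(k)\in\cT$ and $\cO_{C_i}(-k)\in\cF$ for all $i$ and all $k\gg0$. Then $\cT=\cT_B$ for a generic $B$.
\end{prop}

\begin{proof}
Start with any generic $B$. Each of the finitely many simple objects of $\cS_B$ is a sheaf or is of the form $L[1]$, with $L$ a pure sheaf. A pure sheaf is an iterated extension of line bundles on the curves $C_i$. So, for a sufficiently ample line bundle $H$, all the sheaves $L\otimes H^{-1}$ belong to $\cF$. We have $\cS_{B-H}=\cS_B\otimes H^{-1}$. After replacing $B$ with $B-H$, we thus have $\Hom(\cT,S[-1])=0$ for each simple object $S$ of $\cS_B$. This implies $\Hom(\cT,\cF_B)=0$, that is, $\cT\subset\cT_B$.

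Fix $k$ such that $\cO_{C_i}(k)\in\cT$ and $\cO_{C_i}(-k)\in\cF_B$ for all $i$. If $\cT\subset\cT_{B'}\subset\cT_B$, then
\[
1-k<B'\cdot C_i<1+k\quad\text{for all }i .
\]
Only finitely many alcoves meet this region. Therefore, repeated application of Lemma \ref{lem_step} leads from $\cT_B$ to $\cT$ in finitely many steps.
\end{proof}

\begin{prop}
\label{prop_direction}
Let $(\cT,\cF)$ be a torsion pair in an alcove heart $\cB$. There is a nonzero $\omega\in N^1$ such that $\omega\cdot\beta(T)\leq0$ whenever $T$ is the torsion part of an object of $\cB$ of class $\delta$.
\end{prop}

\begin{proof}
Let $B_0$ be in the alcove of $\cB$, so that $\cT_{B_0}=\cB$. We apply Lemma \ref{lem_step} repeatedly.

Suppose that the process stops. Then $\cT=\cT_B$ for a generic $B$, which we may take different from $B_0$. Set $\omega=B-B_0$. For $F\in\cF$, we have
\[
\omega\cdot\beta(F)=\theta_{B_0}(F)-\theta_B(F)\geq0 .
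\]
The torsion part and the torsion-free part of an object of class $\delta$ have opposite support cycles, so the claim follows.

Suppose that it does not stop. We obtain points $B_k$ in pairwise distinct alcoves with $\cT\subset\cT_{B_k}$. Then $\|B_k\|\to\infty$, and we let $\omega$ be a limit point of $B_k/\|B_k\|$. For $T\in\cT$, we have $B_k\cdot\beta(T)\leq\chi(T)$ for all $k$. Hence $\omega\cdot\beta(T)\leq0$.
\end{proof}

\section{The local amplitude}
\label{sec_amplitude}
In this section, $\cE$ is a class of objects of $\cD$, not all zero. We assume that it is \emph{uniformly bounded}, that is, the cohomology sheaves of its members vanish outside a fixed finite set of degrees. We also assume that it has \emph{no negative extensions}:
\[
\Hom(E,E'[i])=0\quad\text{for all }E,E'\in\cE\text{ and }i<0 .
\]

\begin{de}
For $F\in\cD$, we set
\begin{align*}
t(F)&=\sup\{i\ |\ \Hom(E[i],F)\neq0\text{ for some }E\in\cE\},\\
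d(F)&=\inf\{i\ |\ \Hom(F,E[i])\neq0\text{ for some }E\in\cE\},
\end{align*}
and $m(F)=t(F)-d(F)\in\ZZ\cup\{-\infty\}$. For a closed point $y\in C$, we write $t(y)$, $d(y)$ and $m(y)$ for the values at $\cO_y$. We call $m(y)$ the \emph{local amplitude} of $\cE$ at $y$. We denote its maximum by $m$, and we denote by $\Sigma$ the set of points where the maximum is attained.
\end{de}

Notice that $t(y)$ is the supremum of the numbers $\sup E_y$, and $d(y)$ is the infimum of the numbers $\depth_yE$, for $E\in\cE$.

\begin{ex}
If $\cE=\cS$, then $m=0$. If $C_1$ and $C_3$ are disjoint, the object $\cO_{C_1}\oplus\cO_{C_3}[k]$ has $m=-1$ for every $k$. For the Atiyah flop, the spherical twist in $\cO_C$ takes a skyscraper sheaf to a complex with cohomology sheaves $\cO_C(-1)$, $\cO_C^{2}$, $\cO_C$ in degrees $-1,0,1$. It has $t(y)=1$ and $d(y)=0$ at each point, so that $m=1$.
\end{ex}

Given $E,E'\in\cE$, we write $G=\RHom(E,E')$. This complex is bounded below, and its cohomology sheaves are coherent and supported on $C$. Since $C$ has dimension one, for any closed subset $V\subset C$ we have exact sequences
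\begin{equation}
\label{eq_local_global}
0\to H^1_V(Y,\cH^{i-1}G)\to\Hom(E,R\underline{\Gamma}_VE'[i])\to H^0_V(Y,\cH^iG)\to0 .
\end{equation}
For $V=C$, the middle term is $\Hom(E,E'[i])$. Therefore, the following condition holds whenever $m\geq1$:
\begin{itemize}
\item[$(\ast)$] we have $m\geq0$ and, for all $E,E'\in\cE$, the sheaf $\cH^{-m}G$ is pure and $H^1(Y,\cH^{-m-1}G)=0$.
\end{itemize}
The case $m=0$ will be needed in section~\ref{sec_simple}. We assume $(\ast)$ for the rest of this section.

\begin{lem}
\label{lem_locus}
The set $\Sigma$ is a union of curves, and it contains the supports of all the sheaves $\cH^{-m-1}G$. On each connected component $V$ of $\Sigma$, the functions $t$ and $d$ take constant values $t_V$ and $d_V$. Each curve in $V$ is contained in the support of $\cH^{t_V}E$ and in the support of $\cH^{d_V-1}E'$, for some $E,E'\in\cE$.
\end{lem}

\begin{proof}
Suppose that a curve $C_i$, with generic point $\eta$, lies in the support of $\cH^{-m-1}G$. Then $\inf E'_\eta-\sup E_\eta\leq-m-1$. For each closed point $y\in C_i$, Lemma \ref{lem_depth} (i) gives
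\begin{equation}
\label{eq_generic}
t(y)\geq\sup E_\eta,\qquad d(y)\leq\inf E'_\eta+1 .
\end{equation}
Hence $m(y)\geq m$, and all these inequalities are equalities. So $C_i\subset\Sigma$, the functions $t$ and $d$ are constant on $C_i$, and the last claim holds for $C_i$.

By Lemma \ref{lem_depth} (ii), we have $\depth_yG\geq-m$ at every point. So $\cH^{-m-1}G$ is pure, and its support is a union of curves as above. Conversely, let $y\in\Sigma$. Choose $E$ and $E'$ attaining $t(y)$ and $d(y)$, so that $\depth_yG=-m$. Since $\cH^{-m}G$ is pure, Lemma \ref{lem_depth} (i) shows that $y$ lies on a curve in the support of $\cH^{-m-1}G$. Thus the curves considered above cover $\Sigma$.
\end{proof}

We now fix a connected component $V$ of $\Sigma$. Notice that $t_V-d_V=m$.

\begin{lem}
\label{lem_window}
There is a generic $B_V\in N^1(Y_V)$ such that every object $F$ of the alcove heart $\cB_V=(\cS_V)_{B_V}$ satisfies
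\[
t(F)\leq t_V\quad\text{and}\quad d(F)\geq d_V .
\]
\end{lem}

\begin{proof}
On a neighbourhood of $V$, each object of $\cE$ has its cohomology in degrees between $d_V-1$ and $t_V$. So, for a sheaf $F\in\cS_V$, we have $t(F)\leq t_V$, $d(F)\geq d_V-1$ and
\begin{equation}
\label{eq_extremal}
\begin{split}
\Hom(E[t_V],F)&=\Hom(\cH^{t_V}E,F),\\
\Hom(F,E'[d_V-1])&=\Hom(F,\cH^{d_V-1}E').
\end{split}
\end{equation}
Let $\cT$ be the class of sheaves $F\in\cS_V$ with $d(F)\geq d_V$. By \eqref{eq_extremal}, it is a torsion class, and the corresponding torsion-free class $\cF$ contains the subsheaves of the $\cH^{d_V-1}E'$ which are supported on $V$. By the definition of $d_V$, the skyscraper sheaves at the points of $V$ belong to $\cT$.

Let $F\in\cS_V$ be a quotient of some $\cH^{t_V}E$. We claim that $F\in\cT$. Otherwise, \eqref{eq_extremal} gives morphisms
\[
E[t_V]\to F\to E'[d_V-1]
\]
whose composition is nonzero on $\cH^0$. This is a nonzero extension of degree $-m-1<0$, which is impossible.

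By Lemma \ref{lem_locus}, for each curve $C_i\subset V$, some $\cH^{t_V}E$ has a quotient $\cO_{C_i}(a)$, and some $\cH^{d_V-1}E'$ has a subsheaf $\cO_{C_i}(b)$. Hence $\cO_{C_i}(k)$ lies in $\cT$ for $k\geq a$ and in $\cF$ for $k\leq b$. By Proposition \ref{prop_sheaves}, we have $\cT=\cT_{B_V}$ for a generic $B_V$.

The objects of $\cT$ satisfy both inequalities of the statement. Let $F\in\cF$. By the claim, $\Hom(\cH^{t_V}E,F)=0$ for all $E$, so that $t(F)\leq t_V-1$. The shift increases $t$ and $d$ by one, so $F[1]$ satisfies both inequalities as well. Finally, they are preserved by extensions.
\end{proof}

\begin{lem}
\label{lem_pair}
Suppose that $H^0_V(Y,\cH^{-m}G)=0$ for all $E,E'\in\cE$, as is the case if $m\geq1$. Then there is a torsion pair $(\cT_V,\cF_V)$ in $\cB_V$ such that $m(F)<m$ for every $F$ in $\cT_V$ or in $\cF_V$.
\end{lem}

\begin{proof}
The sheaf $\cH^{-m-1}G$ is supported on $\Sigma$, in which $V$ is open and closed. So $H^1_V(Y,\cH^{-m-1}G)$ is a direct summand of $H^1(Y,\cH^{-m-1}G)=0$. By \eqref{eq_local_global}, we have
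\begin{equation}
\label{eq_vanishing}
\Hom(E[t_V],R\underline{\Gamma}_VE'[d_V])=0\quad\text{for all }E,E'\in\cE .
\end{equation}

By Lemma \ref{lem_window}, the functors $\Hom(E[t_V],-)$ and $\Hom(-,E'[d_V])$ are left exact on $\cB_V$. Therefore, the objects $F\in\cB_V$ with $d(F)>d_V$ form a torsion class $\cT_V$. They satisfy $m(F)<m$. It remains to prove that $t(F)<t_V$ for each torsion-free $F$.

Suppose that $F$ is torsion-free and that $u:E[t_V]\to F$ is nonzero. We replace $F$ with a subobject of minimal length through which $u$ factors. By left exactness, composition with $u$ is then injective on $\Hom(F,F')$ for each $F'\in\cB_V$. Together with Lemma \ref{lem_window}, this shows that the cone $L$ of $u$ satisfies
\begin{equation}
\label{eq_cone}
\Hom(L,F'[i])=0\quad\text{for all }F'\in\cB_V\text{ and }i\leq0 .
\end{equation}
Since $F\notin\cT_V$, there is a nonzero morphism $F\to E'[d_V]$ with $E'\in\cE$. Set $J=R\underline{\Gamma}_VE'[d_V]$. Morphisms from an object of $\cD_V$ to $E'[d_V]$ are the same as morphisms to $J$. So we obtain a nonzero morphism $v:F\to J$, and Lemma \ref{lem_window} gives
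\begin{equation}
\label{eq_J}
\Hom(F'[i],J)=0\quad\text{for all }F'\in\cB_V\text{ and }i>0 .
\end{equation}

By \eqref{eq_vanishing}, we have $vu=0$, so $v$ factors through a morphism $w:L\to J$. The object $J$ is represented by a bounded complex of quasi-coherent sheaves supported on $V$. This complex is the filtered union of its coherent subcomplexes. Since $L\in D^b(\coh Y)$, the morphism $w$ factors through one of them, say $J_0\in\cD_V$. Consider the truncations of $J_0$ with respect to $\cB_V$. By \eqref{eq_cone}, the morphism $L\to J_0$ factors through $\tau_{<0}J_0$. By \eqref{eq_J}, we have $\Hom(\tau_{<0}J_0,J)=0$. Hence $w=0$ and $v=0$, a contradiction.
\end{proof}

\section{A reduction of the local amplitude}
We now use the torsion pairs of the previous section to choose a new birational model.

\begin{prop}
\label{prop_model}
Let $\Sigma\subset C$ be a union of $s\geq1$ curves. For each connected component $V$ of $\Sigma$, let $B_V\in N^1(Y_V)$ be generic and let $(\cT_V,\cF_V)$ be a torsion pair in $\cB_V=(\cS_V)_{B_V}$. There is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ and a union $\Sigma'$ of at most $s-1$ exceptional curves of $Y'$ such that, for each closed point $y'$ of $Y'$, the object $F=\Psi(\cO_{y'})$ satisfies one of the following:
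\begin{itemize}
\item[$\mathrm{(a)}$] $F\cong\cO_y$ for a point $y\notin\Sigma$;
\item[$\mathrm{(b)}$] $F$ lies in $\cT_V$ or in $\cF_V$, for some $V$;
\item[$\mathrm{(c)}$] $F$ lies in some $\cB_V$, and $y'\in\Sigma'$.
\end{itemize}
\end{prop}

\begin{proof}
We choose three elements of $N^1$.
\begin{itemize}
\item Let $B$ be a generic point whose restriction to each $V$ lies in the alcove of $B_V$. Then $\cB_V=\cS_B\cap\cD_V$.
\item Let $\omega_0$ vanish on the curves of $\Sigma$ and take positive, rationally independent values on the other curves.
\item Let $\omega_1$ restrict on each $V$ to the nonzero class given by Proposition \ref{prop_direction} for $(\cT_V,\cF_V)$.
\end{itemize}
Let $\mathfrak{c}$ be a chamber whose closure contains $\omega_0+\varepsilon\omega_1$ for all small $\varepsilon\geq0$. We apply Corollary \ref{cor_models} to a stability condition over a point of $\{B\}\times\mathfrak{c}$ with $\cP(\frac12,\frac32]=\cS_B$ (cf.\ Remark \ref{rem_tube}). We obtain a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that $\Psi^{-1}\cS_B$ is a tilt of $\cS(Y')$ containing the skyscraper sheaves. We identify the groups $N_1$ of $Y$ and $Y'$ through $\Psi$. The classes $\omega_0+\varepsilon\omega_1$ are then nef on $Y'$ for small $\varepsilon\geq0$.

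Let $\Sigma'$ be the union of the exceptional curves of $Y'$ on which both $\omega_0$ and $\omega_1$ vanish. The classes of these curves are linearly independent. They are integral and killed by $\omega_0$, so they lie in the span of the $s$ curves of $\Sigma$. Since $\omega_1$ does not vanish on this span, there are at most $s-1$ of them.

Let $F=\Psi(\cO_{y'})$. If $T$ is a subobject of $F$ in $\cS_B$, then $\Psi^{-1}T$ is a sheaf on $Y'$. Therefore,
\begin{equation}
\label{eq_nef}
(\omega_0+\varepsilon\omega_1)\cdot\beta(T)\geq0\quad\text{for all small }\varepsilon\geq0 .
\end{equation}
For $T=\cH^{-1}(F)[1]$ and $\varepsilon=0$, we obtain $\omega_0\cdot\beta(\cH^{-1}F)=0$, because $\omega_0$ is also nef on $Y$. Since $\beta(F)=0$, the same holds for $\cH^0F$. So $F$ is supported on the union of $\Sigma$ and a finite set. As $F$ is indecomposable of class $\delta$, either (a) holds or $F$ lies in some $\cB_V$.

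Suppose that $F\in\cB_V$ and that (b) fails. The torsion part $T$ of $F$ is then a nonzero proper subobject. We have $\omega_0\cdot\beta(T)=0$ and $\omega_1\cdot\beta(T)\leq0$. By \eqref{eq_nef}, it follows that $\omega_1\cdot\beta(T)=0$. The nef classes $\omega_0+\varepsilon\omega_1$ thus vanish on each curve in the support of the sheaf $\Psi^{-1}T$, so these curves lie in $\Sigma'$.

The sheaf $\Psi^{-1}T$ has a nonzero map to $\cO_{y'}$, so $y'$ is in its support. If $y'$ were an isolated point of the support, this sheaf would have a nonzero direct summand which is an iterated extension of copies of $\cO_{y'}$. This is impossible, since $T$ has smaller length than $F$. Hence $y'\in\Sigma'$, and (c) holds.
\end{proof}

\begin{teo}
\label{teo_reduction}
Let $\cE\subset\cD(Y)$ be a uniformly bounded class of objects with no negative extensions. There is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that the local amplitude of $\Psi^{-1}\cE$ is at most $0$ at every point.
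\end{teo}

\begin{proof}
Both hypotheses on $\cE$ are preserved by equivalences (cf.\ Appendix \ref{appendix}). Suppose that $m\geq1$. By Lemma \ref{lem_locus}, the set $\Sigma$ is a union of $s\geq1$ curves. We apply Proposition \ref{prop_model} to the hearts of Lemma \ref{lem_window} and the torsion pairs of Lemma \ref{lem_pair}.

The local amplitude of $\Psi^{-1}\cE$ at $y'$ is $m(F)$, where $F=\Psi(\cO_{y'})$. It is less than $m$ in cases (a) and (b), and at most $m$ in case (c). So either the maximum of the local amplitude decreases, or it stays the same and is attained on at most $s-1$ curves. We conclude by induction on the pair $(m,s)$, ordered lexicographically.
\end{proof}

\section{Connectedness of the stability manifold}
In this section, we apply Theorem \ref{teo_reduction} to bounded hearts.

\begin{cor}
\label{cor_skyscrapers}
For each bounded heart $\cA\subset\cD(Y)$, there is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that each $\Psi(\cO_{y'})$ lies in a shift of $\cA$.
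\end{cor}

\begin{proof}
The class $\cE=\cA$ is uniformly bounded and has no negative extensions. Suppose that the lowest and the highest nonzero $\cA$-cohomology objects of $F$ are in degrees $a$ and $b$. Then $t(F)=-a$ and $d(F)=-b$, so that $m(F)=b-a$. The claim follows from Theorem \ref{teo_reduction}.
\end{proof}

\begin{teo}
\label{teo_hearts}
Let $\cA\subset\cD(Y)$ be a bounded heart. Suppose that some homomorphism $\theta:K(\cD)\to\RR$ is positive on all the nonzero objects of $\cA$. Then $\cA$ is a shift of an alcove heart. In particular, this holds if $\cA$ is of finite length.
\end{teo}

\begin{proof}
By Corollary \ref{cor_skyscrapers}, we may assume that $\cO_y\in\cA[k_y]$ for each closed point $y\in C$. For the class $\cE=\cA$, we then have $t(y)=d(y)=k_y$.

Let $\eta$ be the generic point of a curve $C_i$. Since $\cA$ generates $\cD$, there is an object $E\in\cA$ with $E_\eta\neq0$. As in \eqref{eq_generic}, for each $y\in C_i$ we have
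\[
\sup E_\eta\leq k_y\leq\inf E_\eta+1\leq\sup E_\eta+1 .
\]
So $k_y$ takes at most two consecutive values on $C_i$. On the other hand, we have $(-1)^{k_y}\theta(\delta)>0$, so all the $k_y$ have the same parity. Hence $k_y$ is constant on each $C_i$, and therefore on $C$. After shifting $\cA$, and changing the sign of $\theta$ accordingly, we may assume that $k_y=0$ for all $y$. Then $\theta(\delta)>0$.

Each $E\in\cA$ now satisfies $\sup E_y\leq0$ and $\inf E_y\geq\depth_yE-1\geq-1$ at every point. So $\cA$ is the tilt of $\cS$ at a torsion pair $(\cT,\cF)$, and $\cT$ contains the skyscraper sheaves. The proper quotients of $\cO_{C_i}(k)$ have finite support, so this sheaf lies in $\cT$ or in $\cF$. Which case occurs is decided by the sign of
\[
\theta(\cO_{C_i}(k))=\theta(\cO_{C_i})+k\,\theta(\delta).
\]
Thus Proposition \ref{prop_sheaves} applies, and $\cA=\cS_B$ for a generic $B$. For the last claim, we take for $\theta$ the length.
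\end{proof}

\begin{teo}
\label{teo_connected}
Every stability condition on $\cD(Y)$ has the support property, and the manifold $\Stab\cD(Y)$ is connected.
\end{teo}

\begin{proof}
Let $(Z,\cP)$ be a stability condition. Since $K(\cD)$ is countable, there is a phase $\phi$ with $\cP(\phi)=0$. The homomorphism $\mathrm{Im}(e^{-\sqrt{-1}\pi\phi}Z)$ is positive on the nonzero objects of $\cP(\phi,\phi+1]$. By Theorem \ref{teo_hearts}, this category is a shift of an alcove heart $\cB$. After a rotation, we may thus assume that $\cP(\frac12,\frac32)=\cB$.

The stability conditions with this property are parametrized by the values of $Z$ on the simple objects of $\cB$, which range over the open left half-plane. They have the support property and form a connected set. This set meets $\Sn(Y)$, so it lies in the connected component of $\Stab\cD(Y)$ which contains $\Sn(Y)$. Rotations preserve both the support property and the connected components.
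\end{proof}

\section{Simple complexes and autoequivalences}
\label{sec_simple}

\begin{teo}
\label{teo_simple}
Let $E\in\cD(Y)$ be a simple complex. There is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that a shift of $\Psi^{-1}E$ is either a skyscraper sheaf or a pure sheaf which is a simple object of $\cS(Y')_B$, for some generic $B$.
\end{teo}

\begin{proof}
We first show that a standard equivalence turns $E$ into a shifted sheaf. We use the notation of section~\ref{sec_amplitude}, with $\cE=\{E\}$. By Theorem \ref{teo_reduction}, we may assume that $m\leq0$.

If $m<0$, then $\sup E_y<\depth_yE\leq\inf E_y+1$ at each point of the support of $E$. If the support is finite, then $\sup E_y\leq\depth_yE=\inf E_y$ at each of its points. In both cases, the cohomology sheaves of $E$ have disjoint supports. As $E$ is indecomposable, it is a shifted sheaf.

Suppose now that $m=0$ and that the support of $E$ has dimension one. Consider \eqref{eq_local_global} with $V=C$ and $i=0$. The middle term is spanned by the identity, whose image in $H^0(Y,\cH^0G)$ has the same support as $E$. It follows that $H^1(Y,\cH^{-1}G)=0$ and that $\cH^0G$ is pure. So $(\ast)$ holds, and $\Sigma$ is a union of $s\geq1$ curves in the support of $E$. We argue by induction on $s$.

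If the support of $E$ is not contained in a connected component of $\Sigma$, then $H^0_V(Y,\cH^0G)=0$ for each component $V$. So Lemma \ref{lem_pair} applies, and we decrease $(m,s)$ as in the proof of Theorem \ref{teo_reduction}.

Otherwise, $\Sigma=V$ is connected and $E\in\cD_V$. After a shift, we have $t_V=d_V=0$. Lemma \ref{lem_window} then says that there are no negative extensions between $E$ and $\cB_V$, in either direction. Hence $E\in\cB_V$. Let $\cT_V$ be the torsion class of the objects of $\cB_V$ with no nonzero map to a proper subobject of $E$. It contains $E$, because $\End(E)=\CC$. So the torsion-free objects satisfy $t(F)<0$, and hence $m(F)<0$. We apply Proposition \ref{prop_model} to this torsion pair. The pair $(m,s)$ decreases, unless some $F=\Psi(\cO_{y'})$ lies in $\cT_V$ and has a nonzero map to $E$. Such a map is an epimorphism. In that case, $\Psi^{-1}E$ is a quotient of $\cO_{y'}$ in a tilt of $\cS(Y')$. So it is $\cO_{y'}$ itself or the cone of a surjection from a sheaf onto $\cO_{y'}$. Either way, it is a shifted sheaf.

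We may therefore assume that $E$ is a sheaf. If $E$ contains $\cO_y$, there is a nonzero composition $E\to\cO_y\to E$, and so $E\cong\cO_y$. Suppose that $E$ is pure. Choose $a$ such that $L=\bigoplus_i\cO_{C_i}(a)$ has no nonzero map to $E$. Let $(\cT,\cF)$ be the torsion pair in $\cS$ with
\[
\cF=\{F\ |\ \Hom(E\oplus L,F)=0\}.
\]
By Proposition \ref{prop_sheaves}, we have $\cT=\cT_B$ for a generic $B$. Let $S$ be a simple subobject of $E$ in $\cS_B$. It is a sheaf in $\cT$, and it is an extension of a subsheaf of $E$ by a sheaf in $\cF$. So $\Hom(L,S)=0$. Since $S\notin\cF$, there is a nonzero map $E\to S$. The composition $E\to S\to E$ is nonzero, hence invertible, and $E\cong S$.
\end{proof}

\begin{cor}
\label{cor_auto}
Let $\Phi$ be a $\CC$-linear triangle autoequivalence of $\cD(Y)$. There is an integer $k$ such that $\Phi[k]$ fixes $\delta$ and preserves $\Sn(Y)$. Moreover, there is a standard equivalence $\Psi:\cD(Y')\to\cD(Y)$ such that $\Psi^{-1}\Phi[k]$ maps $\cS(Y)$ onto $\cS(Y')$.
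\end{cor}

\begin{proof}
The objects $\Phi(\cO_y)$ form an uncountable family of pairwise non-isomorphic simple complexes. By Remark \ref{rem_tube}, only countably many of them are shifts of simple objects of alcove hearts. So Theorem \ref{teo_simple} implies that $\Phi(\delta)=\pm\delta$.

Let $B$ be generic. By Theorem \ref{teo_hearts}, after composing $\Phi$ with a shift, $\Phi(\cS_B)$ is an alcove heart. It contains an object of class $\Phi(\delta)$, so $\Phi(\delta)=\delta$. Let $\omega$ be ample, with rationally independent values on the curves $C_i$. The stability condition $\Phi(\sigma_{B,\omega})$ is normalized, and it belongs to $\Sn(Y)$ by Remark \ref{rem_tube}. Hence $\Phi$ preserves $\Sn(Y)$. The imaginary part of the central charge of $\Phi(\sigma_{B,\omega})$ is injective on $N_1$, so it lies in a chamber. By Corollary \ref{cor_models}, we have $\Phi(\sigma_{B,\omega})=\Psi(\sigma_{B',\omega'})$ for a standard equivalence $\Psi$. The last claim follows by comparing the hearts $\cP(0,1]$.
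\end{proof}

\begin{rem}
Hirano--Wemyss \cite{HW23} determined the group of $R$-linear Fourier--Mukai autoequivalences which preserve $\Sn(Y)$. Corollary \ref{cor_auto} shows that, up to a shift, this condition is always satisfied.
\end{rem}

\appendix
\section{A short reminder on tilts, stability conditions and depth}
\label{appendix}

\subsection{Hearts and tilts}
A \emph{bounded heart} is the heart of a bounded t-structure. If $(\cT,\cF)$ is a torsion pair in a bounded heart $\cA$, the extension closure of $\cF[1]$ and $\cT$ is again a bounded heart, called the \emph{tilt} of $\cA$ \cite{HRS96}. Conversely, a bounded heart whose objects have their $\cA$-cohomology in degrees $-1$ and $0$ is a tilt of $\cA$ \cite[Lem.~1.1.2]{Pol07}. Let $T'$ be a subobject, in the tilt, of an object $T\in\cT$. By the long exact sequence of cohomology, $T'$ lies in $\cT$, and the kernel of $T'\to T$ in $\cA$ lies in $\cF$. In a noetherian heart, any class closed under quotients and extensions is a torsion class.

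Suppose that a triangulated category has a bounded heart $\cB$ of finite length with finitely many simple objects, as $\cD(Y)$ does. For any bounded heart $\cA$, these simple objects have their $\cA$-cohomology in some interval $[-r,r]$. Then all the objects of $\cB$ have their $\cA$-cohomology in $[-r,r]$, and all the objects of $\cA$ have their $\cB$-cohomology in $[-r,r]$. So a class of objects which is uniformly bounded for one bounded heart is uniformly bounded for all of them.

\subsection{Stability conditions}
A \emph{stability condition} on $\cD$ \cite{Bri07} consists of a homomorphism $Z:K(\cD)\to\CC$ and a slicing $\cP$ such that $Z(E)\in\RR_{>0}\,e^{\sqrt{-1}\pi\phi}$ for each nonzero $E\in\cP(\phi)$. The categories $\cP(\phi,\phi+1]$ are bounded hearts. The \emph{support property} requires that $|Z(E)|/\|E\|$ be bounded below by a positive constant on the nonzero semistable objects, for a fixed norm on $K(\cD)\otimes\RR$. The stability conditions with the support property form a complex manifold $\Stab\cD$. The universal cover of $GL_2^+(\RR)$ acts continuously on it, by transforming $Z$ and relabelling the phases.

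\subsection{Depth}
For a complex $G$ and a point $x$ of $Y$, we write $\sup G_x$ and $\inf G_x$ for the highest and the lowest degree in which the stalk $G_x$ has nonzero cohomology. For a closed point $y$, we set
\[
\depth_yG=\inf\{i\ |\ \Hom(\cO_y,G[i])\neq0\}.
\]
The following facts are classical, cf.\ \cite{Fox79}.

\begin{lem}
\label{lem_depth}
Let $y\in C$ be a closed point.
\begin{itemize}
\item[$\mathrm{(i)}$] Let $G$ be a bounded below complex with coherent cohomology supported on $C$. Then $\depth_yG$ is the least $i$ such that $\cH^iG$ has a nonzero section supported at $y$, or the support of $\cH^{i-1}G$ contains a curve through $y$. In particular, $\inf G_y\leq\depth_yG\leq\inf G_y+1$.
\item[$\mathrm{(ii)}$] For $E,E'\in\cD$, we have $\depth_y\RHom(E,E')=\depth_yE'-\sup E_y$.
\end{itemize}
\end{lem}

\begin{proof}
The depth is the least $i$ with $H^i_y(G)\neq0$. This group is an extension of $H^0_y(\cH^iG)$ by $H^1_y(\cH^{i-1}G)$. The latter is nonzero exactly when the stalk of $\cH^{i-1}G$ at $y$ has dimension one. This proves (i).

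For (ii), we use the isomorphism
\[
\Hom(\cO_y,\RHom(E,E')[i])\cong\Hom(\cO_y\otimes^LE,E'[i]).
\]
The complex $\cO_y\otimes^LE$ is a direct sum of shifts of $\cO_y$. By Nakayama's lemma, its highest degree is $\sup E_y$.
\end{proof}

\end{document}
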